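# Infrared Bounds for Commutators: Néel Order in the Maximally Frustrated $J_1$–$J_2$ Antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $J_1$–$J_2$ Heisenberg antiferromagnet on the square lattice is a standard model of quantum frustration. At $J_2=J_1/2$, the Hessian of its classical energy vanishes on lines of momenta, and linear spin-wave theory predicts that Néel order melts for every spin $S$. On this basis, Chandra and Douçot proposed in 1988 that a spin liquid exists at arbitrarily large $S$. The usual infrared bound diverges at the same point and cannot decide the question. We prove that the order survives: for all sufficiently large $S$, the ground state has Néel long-range order on the whole closed interval $0\le J_2\le J_1/2$. The normalized squared order parameter is at least $1-O(S^{-1}\log^2S)$. The main tool is an infrared bound for commutators of the operators coupled across a reflection plane. It also gives Néel order at positive temperature on the cubic lattice, up to and including the degenerate point $J_2=J_1/4$.

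## 1. Introduction

This paper concerns a general difficulty in the theory of ordered phases. When a small parameter, such as the temperature or the inverse spin, concentrates a state near a classical minimizer, the fluctuations are usually estimated by a Gaussian law built from the inverse Hessian of the energy. For reflection positive systems, infrared bounds turn this estimate into a theorem [7, 9, 10]. In a frustrated system, however, the Hessian may have many zero modes that no symmetry protects. The Gaussian fluctuations then diverge, and one cannot tell whether the order has been destroyed or the approximation has failed.

Our idea is to bound nonlinear observables as well as linear ones. The operators coupled across a reflection plane may be blind to the soft modes while their commutators are not.

We develop this idea for the spin-$S$ antiferromagnet on the square lattice with nearest-neighbor coupling $J_1$ and diagonal coupling $J_2$. Its classical ground state is the Néel state for $J_2<J_1/2$ and is highly degenerate at $J_2=J_1/2$. Chandra and Douçot [5] found that the first spin-wave correction to the magnetization diverges there. They proposed that a disordered phase surrounds this point however large $S$ is. Self-consistent and higher-order approximations [6, 14, 20] instead predict that interactions between spin waves stabilize the Néel state, an instance of order by disorder [11, 18, 19].

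Rigorous work has stopped short of this point. For $J_2=0$, ground-state order was obtained by Neves and Perez [15] with the method of Dyson, Lieb and Simon [7], and refined in [1, 12]. Kishi and Kubo [13] carried the method over to $J_2>0$. The resulting criterion contains an integral that diverges at $J_2=J_1/2$, so for each $S$ it covers only an interval ending strictly below that value. To our knowledge, the endpoint was not known to be ordered for any $S$. Chessboard estimates have established order by disorder in several classical and large-spin models [2, 3, 4], but they give discrete symmetry breaking at positive temperature.

Our first contribution is a Gaussian domination inequality for time-ordered quadratic expressions in the operators that cross a mirror. At the degenerate point, these operators are the sums of two neighboring spins. They annihilate the staggered mode, but two overlapping sums satisfy
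$$[\,S^1_{x-e_1}+S^1_x,\;S^2_x+S^2_{x+e_1}\,]=iS^3_x .$$
Smearing this commutator over a short imaginary time gives an operator that is close to a single spin and obeys an infrared bound, with a constant polynomial in $S$.

Our second contribution is the resulting proof of Néel order. We use the new bound only in thin tubes around the soft lines, which makes its large constant harmless. Outside the tubes, the ordinary bound loses only logarithms.

Section 2 presents the model and the main theorem. Section 3 recalls the spin-wave approximation and introduces the smeared commutators. Section 4 proves the domination inequality, and Section 5 applies it to the square and cubic lattices. Three technical proofs are given in the appendices.

## 2. General Framework and Objectives

### 2.1. A frustrated spin model

Let $d\in\{2,3\}$ and $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with $L\ge6$ even. Each site carries spin operators $\mathbf S_x=(S^1_x,S^2_x,S^3_x)$ of spin $S\in\{\frac12,1,\frac32,\dots\}$. Setting $J_1=1$ and $J_2=j$, the Hamiltonian is
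$$\mathcal H=\sum_{\langle x,y\rangle}\mathbf S_x\cdot\mathbf S_y+j\sum_{\langle\langle x,y\rangle\rangle}\mathbf S_x\cdot\mathbf S_y,\qquad 0\le j\le j_d:=\frac1{2(d-1)} .$$
The first sum runs over edges and the second over diagonals of elementary squares.

We use the rescaled staggered spins $\mathbf n_x=\eta_x\mathbf S_x/S$, where $\eta_x=(-1)^{x_1+\dots+x_d}$. They satisfy
$$\|n^a_x\|=1,\qquad [n^1_x,n^2_x]=\frac{i\eta_x}{S}\,n^3_x\quad\text{and cyclically}. \tag{2.1}$$
The rescaled Hamiltonian is
$$H=S^{-2}\mathcal H=-\sum_{\langle x,y\rangle}\mathbf n_x\cdot\mathbf n_y+j\sum_{\langle\langle x,y\rangle\rangle}\mathbf n_x\cdot\mathbf n_y .$$
The Gibbs state at temperature $T$ is $\langle X\rangle=Z^{-1}\operatorname{Tr}(e^{-\beta H}X)$, with $\beta=S^2/T$. Throughout, $C$ denotes a positive absolute constant whose value may change, and $|x-y|$ is the $\ell^\infty$ distance on $\Lambda$.

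### 2.2. The objective: bounding the Néel order parameter

The quantity of interest is
$$m^2(L,T)=\frac1{L^{2d}}\sum_{x,y\in\Lambda}\langle\mathbf n_x\cdot\mathbf n_y\rangle .$$
Néel long-range order means that it stays bounded away from zero as $L\to\infty$. The ground state is the limit $T\downarrow0$ at fixed $L$.

**Theorem 2.1.** *There is an absolute constant $C$ such that the following holds for every $S$.*

*(i) If $d=2$ and $0\le j\le\frac12$, then*
$$\liminf_{L\to\infty}\ \lim_{T\downarrow0}\ m^2(L,T)\ \ge\ 1-C\,\frac{\log^2(S+1)}{S}.$$

*(ii) If $d=3$, $0\le j\le\frac14$ and $T>0$, then*
$$\liminf_{L\to\infty}\ m^2(L,T)\ \ge\ 1-\frac CS-C\Big(\frac TS\Big)^{4/5}.$$

Thus a single threshold $S_0$ works on the whole closed interval. For $S\ge S_0$, the square lattice has Néel order in its ground state, and the cubic lattice has it up to temperatures proportional to $S$.

### 2.3. A comparison criterion for fluctuations

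For an operator $X$, write $\sigma_t(X)=e^{tH}Xe^{-tH}$ and define
$$g(X)=\tfrac12\langle X^*X+XX^*\rangle,\qquad \chi(X)=\int_0^\beta\langle\sigma_t(X^*)X\rangle\,dt,\qquad c(X)=\langle[X^*,[H,X]]\rangle .$$
All three are nonnegative quadratic forms. For a family $(X_x)$, let $\hat X_k=L^{-d/2}\sum_xe^{ik\cdot x}X_x$, where $k\in(-\pi,\pi]^d$ ranges over the dual torus. We abbreviate $n_x=n^3_x$.

Rotation invariance gives $\langle n_x^2\rangle=(S+1)/(3S)$. By Parseval's identity,
$$m^2(L,T)=1+\frac1S-\frac3{L^d}\sum_{k\ne0}g(\hat n_k). \tag{2.2}$$
The operator $[n_x,[H,n_y]]$ vanishes if $|x-y|>1$, and its norm is at most $C/S^2$ by (2.1). Hence
$$c(\hat n_k)\le C/S^2. \tag{2.3}$$

The next lemma is a variant of the Falk–Bruch inequality [7, 8]. It allows the susceptibility $\chi$ to be evaluated on an approximation of the observable.

**Lemma 2.2.** *Let $X,Y$ be operators with $c(X)\le\bar c$ and $\chi(Y)\le\bar\chi$, where $\bar c,\bar\chi>0$. Then*
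$$g(X)\le2g(X-Y)+\frac{4\bar\chi}{\beta}+3\sqrt{\bar\chi\,\bar c}.$$
*Moreover, $\chi(Y'+iY'')=\chi(Y')+\chi(Y'')$ whenever $Y'$ and $Y''$ are self-adjoint.*

The proof is given in Appendix A.

## 3. Smeared Commutators and the Spin-Wave Approximation

### 3.1. Spin waves: a singular Gaussian approximation

Let $\epsilon_i(k)=2-2\cos k_i$. Up to a constant, $H=\frac12\sum_k\omega(k)\,\hat{\mathbf n}_k^*\cdot\hat{\mathbf n}_k$, where
$$\omega(k)=(1-j/j_d)\sum_i\epsilon_i(k)+j\sum_{i<l}\epsilon_i(k)\epsilon_l(k).$$
This function is the Hessian of the classical energy at the Néel state. The Gaussian approximation and the usual infrared bound both measure quantum fluctuations by $S^{-1}\int\omega^{-1/2}$, and thermal fluctuations by $\beta^{-1}\int\omega^{-1}$.

At $j=j_d$, the function $\omega$ vanishes on the coordinate axes. The first integral then diverges for $d=2$, and the second diverges for $d=3$. Near the axes we therefore need a bound that does not come from $\omega$.

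### 3.2. Smearing: a family of approximations of the spin

Call an operator *local at $x$* if it acts only on sites within distance $2$ of $x$. We use the following standard estimate, which goes back to Robinson [17]. Appendix B gives a proof with constants independent of $S$.

**Lemma 3.1.** *There is an absolute $\tau_0\in(0,\frac14]$ with the following property. If $X$ is local at $x$, $Y$ is local at $y$, and $|t|,|t'|\le3\tau_0$, then*
$$\|\sigma_t(X)\|\le2\|X\|,\qquad \|[\sigma_t(X),\sigma_{t'}(Y)]\|\le C\,2^{-|x-y|/2}\|X\|\|Y\|.$$

Consider the two overlapping differences
$$A_x=n^1_x-n^1_{x-e_1},\qquad B_x=n^2_x-n^2_{x+e_1}.$$
By (2.1), $n_x=-iS\eta_x[A_x,B_x]$. Fix $\tau\in(0,\tau_0]$, and let $\rho(s)=\tau^{-1}\operatorname{sgn}(s)$ for $|s|\le\tau$ and $\rho(s)=0$ otherwise. We define the *smeared commutator*
$$N_x=-iS\eta_x\int\rho(s)P_x(s)\,ds,\qquad
P_x(s)=\begin{cases}\sigma_s(A_x)B_x,&s>0,\\ B_x\,\sigma_s(A_x),&s<0.\end{cases} \tag{3.1}$$

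**Proposition 3.2.** *The operator $N_x$ is self-adjoint, and $\|N_x-n_x\|\le C\tau$.*

*Proof.* We have $P_x(s)^*=P_x(-s)$, and $\rho$ is odd. This gives self-adjointness.

The operator $[H,A_x]$ is local at $x$ and has norm at most $C/S$. Since $\sigma_s(A_x)-A_x=\int_0^s\sigma_t([H,A_x])\,dt$, Lemma 3.1 gives $\|\sigma_s(A_x)-A_x\|\le C\tau/S$ for $|s|\le\tau$. Replacing $\sigma_s(A_x)$ by $A_x$ in (3.1) turns $N_x$ into $n_x$. As $\|\rho\|_1=2$ and $\|B_x\|\le2$, the error is at most $C\tau$. $\square$

## 4. Gaussian Domination for Quadratic Observables

From now on we assume $\beta\ge1$, so that $4\tau\le\beta$.

### 4.1. Reflections and path observables

Let $\vartheta x=(x_1,\dots,x_{d-1},1-x_d)$ and $\Lambda_+=\{1\le x_d\le L/2\}$. The *boundary* of $\Lambda_+$ consists of the layers $x_d=1$ and $x_d=L/2$. We call this reflection, or any of its translates, a *mirror*.

For an operator $X$ on $\Lambda_+$, define $\theta X$ in three steps: take the complex conjugate in the standard basis, rotate every spin by $\pi$ about the second axis, and transport by $\vartheta$. The map $\theta$ is antilinear and multiplicative, and it sends $S^a_x$ to $-S^a_{\vartheta x}$. Since $\eta_{\vartheta x}=-\eta_x$,
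$$\theta n^a_x=n^a_{\vartheta x},\qquad \operatorname{Tr}(X\,\theta Y)=\operatorname{Tr}_+X\;\overline{\operatorname{Tr}_+Y}, \tag{4.1}$$
where $\operatorname{Tr}_+$ is the trace on $\Lambda_+$.

Collecting the terms that cross the mirror gives
$$H=H_++\theta H_+-\sum_\alpha V_\alpha\,\theta V_\alpha . \tag{4.2}$$
Here $H_+$ contains the terms inside $\Lambda_+$, and the $V_\alpha$ are the operators
$$\sqrt{1-j/j_d}\;n^a_y\qquad\text{and}\qquad\sqrt j\,(n^a_y-n^a_z). \tag{4.3}$$
In this list $a\in\{1,2,3\}$, the site $y$ runs over the boundary in the first family, and $\{y,z\}$ runs over the edges within the two boundary layers in the second. Indeed, the second family produces the diagonal couplings, together with a nearest-neighbor coupling $-2(d-1)j=-j/j_d$. The first family supplies the rest. Note that $\|V_\alpha\|^2\le2$.

Let $\mathbb T=\mathbb R/\beta\mathbb Z$. We introduce commuting symbols $X[t]$, linear in $X$, which stand for the insertion of $X$ at time $t\in\mathbb T$. For $\beta>t_1>\dots>t_r\ge0$, set
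$$\{X_1[t_1]\cdots X_r[t_r]\}_H=\operatorname{Tr}\big(e^{-(\beta-t_1)H}X_1e^{-(t_1-t_2)H}\cdots X_re^{-t_rH}\big).$$
This expression is invariant under rotations of $\mathbb T$. Hölder's inequality for traces gives
$$|\{X_1[t_1]\cdots X_r[t_r]\}_H|\le\operatorname{Tr}(e^{-\beta H})\prod_l\|X_l\|. \tag{4.4}$$

A *path observable* is a finite sum of formal integrals
$$\int_{\mathbb T^r}f(t_1,\dots,t_r)\,X_1[t_1]\cdots X_r[t_r]\,dt,\qquad r\ge0,$$
with $f$ bounded, measurable and complex valued. Path observables form a commutative algebra. The functional $\{\cdot\}_H$ extends to it by linearity, because coinciding times have measure zero. We write $\mathbb E=Z^{-1}\{\cdot\}_H$. This functional is not assumed to be positive.

A path observable is *upper* if all its operators act on $\Lambda_+$. The map $\theta$ extends antilinearly to upper observables, leaving the times unchanged.

### 4.2. An inequality for one mirror

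Let $\Xi$ be the set of pairs $\xi=(\alpha,t)$, with the product of counting measure and Lebesgue measure. Write $V(\xi)=V_\alpha[t]$. We consider two kinds of upper observables, with bounded complex kernels $f$, and assign a *cost* $\Gamma$ to each:
$$F=\int f(\xi)V(\xi)\,d\xi,\qquad\Gamma(F)=\|f\|_2^2, \tag{4.5}$$
and, for symmetric $f$,
$$F=\frac12\iint f(\xi,\xi')V(\xi)V(\xi')\,d\xi\,d\xi',\qquad\Gamma(F)=\frac12\|f\|_2^2+2\int\|f(\xi,\cdot)\|_1^2\,d\xi. \tag{4.6}$$

**Lemma 4.1.** *Let $F$ be as in (4.5) or (4.6), and let $U,W$ be upper path observables. Then*
$$\operatorname{Re}\mathbb E\big[(U+\theta W+F-\theta F)^2\big]\le\tfrac12\mathbb E\big[(U+\theta U)^2\big]+\tfrac12\mathbb E\big[(W+\theta W)^2\big]+\Gamma(F).$$

*Proof.* We keep track of the Hilbert space in the usual proof of reflection positivity [9]. To an upper observable $G$, associate the vector $\psi_G$ in the symmetric Fock space over $L^2(\Xi)$ with components
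$$\psi_G^{(r)}(\xi_1,\dots,\xi_r)=(Z\,r!)^{-1/2}\,\{G\,V(\xi_1)\cdots V(\xi_r)\}_{H_+},$$
the trace being taken on $\Lambda_+$. By (4.4), the norms of these components decay faster than any exponential. Thus $\psi_G$ is in the domain of every power of the number operator, which justifies the manipulations below.

Expand each exponential in a Dyson series in the last term of (4.2), and apply (4.1). With the inner product antilinear in its first argument, this gives
$$\mathbb E[G\,\theta G']=(\psi_{G'},\psi_G). \tag{4.7}$$
In particular, $\psi:=\psi_1$ is a unit vector.

Let $a(\xi)$ be the annihilation operator, $(a(\xi)\phi)^{(r)}=\sqrt{r+1}\,\phi^{(r+1)}(\xi,\cdot)$. Let $\mathbf F$ be obtained from $F$ by replacing each $V(\xi)$ with $a(\xi)$. The definition of $\psi_G$ shows that
$$\psi_{FG}=\mathbf F\psi_G .$$

Put $u=\psi_U$, $w=\psi_W$, $\varphi=\mathbf F\psi$ and $\varphi'=\mathbf F^*\psi$. Put also $R=\operatorname{Re}(\psi,\psi_{U^2}+\psi_{W^2})$. Expanding the square of $(U+F)+\theta(W-F)$ with (4.7), the left side of the claimed inequality equals
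$$R+2\operatorname{Re}\big[(\varphi',u-w)+(\varphi',\varphi)+(w-\varphi,\,u+\varphi)\big].$$
The first two terms on the right side add up to $R+\|u\|^2+\|w\|^2$. The difference of these two expressions is
$$\|\varphi'\|^2-\|\varphi\|^2-\|u-w-\varphi'+\varphi\|^2\ \le\ (\psi,[\mathbf F,\mathbf F^*]\psi).$$

It remains to bound the commutator. In case (4.5), $[\mathbf F,\mathbf F^*]=\|f\|_2^2$. In case (4.6), the canonical commutation relations give the quadratic case of the Newman–Shapiro identity [16]:
$$[\mathbf F,\mathbf F^*]=\frac12\|f\|_2^2+\int\mathbf G_\xi^*\mathbf G_\xi\,d\xi,\qquad\mathbf G_\xi=\int f(\xi,\xi')a(\xi')\,d\xi'.$$
Let $G_\xi=\int f(\xi,\xi')V(\xi')\,d\xi'$. By (4.7), (4.4) and $\|V_\alpha\|^2\le2$,
$$\|\mathbf G_\xi\psi\|^2=\mathbb E[G_\xi\,\theta G_\xi]\le2\|f(\xi,\cdot)\|_1^2 .$$
In both cases $(\psi,[\mathbf F,\mathbf F^*]\psi)\le\Gamma(F)$. $\square$

### 4.3. From one mirror to the whole torus

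We now use a quadratic version of the maximization argument of [7]. For real $h=(h_x)_{x\in\Lambda}$, write $\|h\|^2=\sum_xh_x^2$.

**Proposition 4.2.** *Let $(F_x)_{x\in\Lambda}$ be path observables, with $F_x$ supported in the layer $\{y:y_d=x_d\}$. Suppose that the following two conditions hold for every mirror.*

*(a) $\theta F_x=F_{\vartheta x}$ for all $x\in\Lambda_+$.*

*(b) Every real combination $\sum b_xF_x$ over the boundary of $\Lambda_+$ has the form (4.5) or (4.6), with cost at most $\beta M\sum b_x^2$.*

*Then, for every real $h$, the observable $X(h)=\sum_xh_x(F_{x+e_d}-F_x)$ satisfies*
$$\operatorname{Re}\mathbb E[X(h)^2]\le\beta M\|h\|^2 .$$

*Proof.* Let $\nu$ be the maximum of $\operatorname{Re}\mathbb E[X(h)^2]$ on the sphere $\|h\|=1$, and let $h$ be a maximizer. Regard $h_x$ as attached to the edge $\{x,x+e_d\}$, and choose a mirror that cuts an edge where $h\ne0$. Write $h=h'+h''+h^0$, according to whether the edge lies in $\Lambda_+$, lies in its complement, or is cut.

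The observable $U=X(h')$ is upper. By (a), $X(h'')=\theta W$ for an upper $W$, and $X(h^0)=F-\theta F$, where $F$ is a combination over the boundary with coefficients $\pm h^0_x$. By (b), $\Gamma(F)\le\beta M\|h^0\|^2$.

Again by (a), $U+\theta U=X(h^+)$ and $W+\theta W=X(h^-)$, where $h^+$ and $h^-$ are the odd extensions of $h'$ and $h''$ across the mirror. Their squared norms are $2\|h'\|^2$ and $2\|h''\|^2$. Lemma 4.1 now gives
$$\nu\le\nu\,(1-\|h^0\|^2)+\beta M\|h^0\|^2 .$$
Since $h^0\ne0$, it follows that $\nu\le\beta M$. $\square$

## 5. Application to the Frustrated Antiferromagnet

### 5.1. Two infrared bounds

The path observable corresponding to the smeared commutator (3.1) is
$$F_x=-iS\eta_x\int_{\mathbb T}dt\int ds\;\rho(s)\,A_x[t+s]\,B_x[t]. \tag{5.1}$$
In a product $F_xF_y$ the four times may interlace, so its expectation is not exactly a susceptibility. The next lemma, proved in Appendix C, shows that the discrepancy has short range.

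**Lemma 5.1.** *For the observables (5.1),*
$$\Big|\,\beta^{-1}\mathbb E[F_xF_y]-\int_0^\beta\langle\sigma_t(N_x)N_y\rangle\,dt\,\Big|\le CS^2\,2^{-|x-y|/2}.$$

We can now state the two bounds. The first is the ordinary infrared bound [7, 13], in the form we need. The second remains finite on the soft lines.

**Proposition 5.2.** *Let $0\le j\le j_d$, $\beta\ge1$ and $0<\tau\le\tau_0$. For all distinct directions $i,l$,*
$$\epsilon_i(k)\epsilon_l(k)\,\chi(\hat n_k)\le C. \tag{5.2}$$
*For each direction $i$, there are self-adjoint operators $N^{(i)}_x$ such that*
$$\|N^{(i)}_x-n_x\|\le C\tau,\qquad\epsilon_i(k)\,\chi(\hat N^{(i)}_k)\le CS^2/\tau. \tag{5.3}$$

*Proof.* After permuting coordinates, we may take $i=d$ and $l=1$.

We first explain how to pass to Fourier modes. Suppose self-adjoint operators $Y_x$ satisfy
$$\chi\Big(\sum_xh_x(Y_{x+e_d}-Y_x)\Big)\le M\|h\|^2\qquad\text{for all real }h. \tag{5.4}$$
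By the last statement of Lemma 2.2, this extends to complex $h$. Taking $h_x=L^{-d/2}e^{ik\cdot x}$ gives $\epsilon_d(k)\chi(\hat Y_k)\le M$. When $F_x=\int_{\mathbb T}Y_x[t]\,dt$, inequality (5.4) is exactly the conclusion of Proposition 4.2.

*The case $j\le j_d/2$.* Take $Y_x=n_x$. The first family in (4.3) shows that Proposition 4.2 applies with $M=2$. This proves (5.2), because $\epsilon_1\le4$. It also proves (5.3), with $N^{(d)}_x=n_x$.

*The case $j>j_d/2$.* Here $j\ge\frac18$. Take $Y_x=n_{x+e_1}-n_x$. The second family in (4.3) gives $M=1/j$, which proves (5.2).

To prove (5.3), we apply Proposition 4.2 to the observables (5.1). We have $\theta A_x=A_{\vartheta x}$ and $\theta B_x=B_{\vartheta x}$. Also, the complex conjugate of $-i\eta_x$ is $-i\eta_{\vartheta x}$. Condition (a) follows.

For a boundary site $x$, we have $A_x=\pm j^{-1/2}V_{\alpha(x)}$ and $B_x=\pm j^{-1/2}V_{\alpha'(x)}$. The labels $\alpha(x)$ and $\alpha'(x)$ are all distinct as $x$ varies. Hence $\sum b_xF_x$ has the form (4.6), and the only nonzero entries of its kernel are
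$$f\big((\alpha(x),t),(\alpha'(x),t')\big)=\pm\frac{iS}{j}\,b_x\,\rho(t-t')$$
and their transposes, with $\rho$ viewed as a function on $\mathbb T$. Since $\|\rho\|_2^2=2/\tau$ and $\|\rho\|_1=2$, condition (b) holds with
$$M=\frac{S^2}{j^2}\Big(\frac2\tau+16\Big)\le\frac{CS^2}\tau .$$

Finally, $X(h)=\sum_x(h_{x-e_d}-h_x)F_x$, and the vector of coefficients has norm at most $2\|h\|$. The matrix $(2^{-|x-y|/2})$ has bounded row sums, hence bounded operator norm. Proposition 4.2 and Lemma 5.1 therefore give (5.4) for $Y_x=N_x$, with constant $M+CS^2\le CS^2/\tau$. Together with Proposition 3.2, this is (5.3). $\square$

For $k\ne0$, let $p\ge q$ be the two largest of the numbers $|k_i|$, and let $i(k)$ be a direction with $|k_{i(k)}|=p$. Set $K=S^2/\tau\ge1$, and recall that $\epsilon_i(k)\ge4k_i^2/\pi^2$. Combining Lemma 2.2, (2.3) and Proposition 5.2 gives
$$g(\hat n_k)\le C\Big(\frac1{\beta p^2q^2}+\frac1{Spq}\Big), \tag{5.5}$$
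$$g(\hat n_k)\le2g\big(\hat n_k-\hat N^{(i(k))}_k\big)+C\Big(\frac K{\beta p^2}+\frac{\sqrt K}{Sp}\Big). \tag{5.6}$$

The remainder in (5.6) needs no infrared bound. For each direction $i$, Parseval's identity gives
$$\frac1{L^d}\sum_kg\big(\hat n_k-\hat N^{(i)}_k\big)=\frac1{L^d}\sum_x\big\langle(n_x-N^{(i)}_x)^2\big\rangle\le C\tau^2. \tag{5.7}$$

Fix $\kappa\in(0,1]$. We use (5.5) when $q\ge\kappa$, and (5.6) in the tubes $q<\kappa$. The sum rule (2.2) then yields
$$1-m^2(L,T)\le C\tau^2+\frac C{L^d}\sum_{q\ge\kappa}\Big(\frac1{\beta p^2q^2}+\frac1{Spq}\Big)+\frac C{L^d}\sum_{\substack{k\ne0\\ q<\kappa}}\Big(\frac K{\beta p^2}+\frac{\sqrt K}{Sp}\Big). \tag{5.8}$$

### 5.2. The square lattice: proof of Theorem 2.1(i)

Let $\beta\to\infty$ at fixed $L$, which removes the two thermal terms in (5.8). Then let $L\to\infty$. The Riemann sums converge to integrals, because the region $0<p\le\delta$ contributes at most $C\delta$ to $L^{-2}\sum1/p$, uniformly in $L$. The integrals satisfy
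$$\int_{q\ge\kappa}\frac{dk}{pq}\le C\log^2\frac\pi\kappa,\qquad\int_{q<\kappa}\frac{dk}p\le C\int_0^\kappa\log\frac\pi q\,dq\le C\sqrt\kappa .$$
Choosing $\kappa=1/K$, we obtain
$$\limsup_{L\to\infty}\ \lim_{T\downarrow0}\ \big(1-m^2(L,T)\big)\le C\Big(\tau^2+\frac{\log^2(\pi K)}S+\frac1S\Big).$$
Take $\tau=\tau_0/(2S)$, so that $K=2S^3/\tau_0$. The right side is then at most $CS^{-1}\log^2(S+1)$. $\square$

**Remark 1.** The same estimates give information at small spin. Fix $k\ne0$, and let $L\to\infty$ through sizes for which $k$ is an allowed momentum. In the ground state, (5.6) and (5.7) give $\limsup L^{-2}g(\hat n_k)\le C\tau^2$ for every $\tau\le\tau_0$. Hence, for every $S$ and every $j\in[0,\frac12]$, there is no magnetic Bragg peak at such a momentum. In particular, there is no magnetic stripe order at $J_2=J_1/2$, although it is classically degenerate with Néel order.

### 5.3. The cubic lattice: proof of Theorem 2.1(ii)

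We may assume $T\le S/2$, since otherwise the claim is trivial for $C\ge2$. Then $\beta\ge1$.

The sums in (5.8) again converge to integrals, because $0<p\le\delta$ contributes at most $C\delta$ to $L^{-3}\sum p^{-2}$. Integrating out the smallest coordinate bounds the measure by $Cq\,dq\,dp$ on $0\le q\le p\le\pi$. Therefore
$$\int_{q\ge\kappa}\frac{dk}{p^2q^2}\le\frac C\kappa,\qquad\int\frac{dk}{pq}\le C,\qquad\int_{q<\kappa}\Big(\frac1{p^2}+\frac1p\Big)dk\le C\kappa .$$
Choosing $\kappa=K^{-1/2}$ gives
$$\limsup_{L\to\infty}\big(1-m^2(L,T)\big)\le C\Big(\tau^2+\frac{\sqrt K}\beta+\frac1S\Big)=C\Big(\tau^2+\frac T{S\sqrt\tau}+\frac1S\Big).$$
The choice $\tau=\tau_0(T/S)^{2/5}$ completes the proof. $\square$

## 6. Conclusions

At large spin, the divergence of linear spin-wave theory at $J_2=J_1/2$ does not signal a spin liquid. The ground state there has Néel order, with an order parameter that tends to its classical value. On the cubic lattice, the Néel temperature at large spin stays positive at $J_2=J_1/4$. Both results follow because reflection positivity controls commutators of the crossing operators, and these commutators recover the modes that the Hessian misses.

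We have not computed the threshold $S_0$, and the proof does not decide whether there is Néel order for small spins such as $S=\frac12$. It also says nothing about $J_2>J_1/2$, where the decomposition (4.2) loses its sign. Whether Néel order extends slightly beyond the classical boundary, as predicted in [14, 20], remains open.

## Appendix A. Proof of Lemma 2.2

Work in an eigenbasis of $H$, with energies $E_a$ and Gibbs weights $w_a=Z^{-1}e^{-\beta E_a}$. Define a measure on $[0,\infty)$ by
$$\mu_X=\sum_{a,b}\frac{w_a+w_b}2\,|X_{ab}|^2\,\delta_{|E_a-E_b|}.$$
Since $w_b-w_a=(w_a+w_b)\tanh(\beta(E_a-E_b)/2)$, we have
$$g(X)=\int d\mu_X,\qquad\chi(X)=\int\frac{2\tanh(\beta E/2)}E\,d\mu_X,\qquad c(X)=\int2E\tanh(\beta E/2)\,d\mu_X,$$
where the middle integrand equals $\beta$ at $E=0$. The identity $\mu_{X^*}=\mu_X$ and the parallelogram law give the last statement of the lemma.

Let $\lambda\ge2/\beta$. The function $\tanh(u)/u$ decreases on $(0,\infty)$, and $\tanh1>\frac12$. Hence
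$$\mu_Y([0,\lambda])\le\lambda\bar\chi,\qquad\mu_X((\lambda,\infty))\le\bar c/\lambda .$$
Since $\mu_X\le2\mu_{X-Y}+2\mu_Y$, it follows that
$$g(X)\le2g(X-Y)+2\lambda\bar\chi+\bar c/\lambda .$$
Take $\lambda=2/\beta+\sqrt{\bar c/\bar\chi}$. $\square$

## Appendix B. Proof of Lemma 3.1

Each term of $H$ has norm at most $3$ and acts on two sites at distance $1$. Each site belongs to at most $18$ terms.

A nonzero nested commutator of $X$ with $r$ terms of $H$ acts on at most $125+r$ sites, all within distance $r+2$ of $x$. Its norm is at most $6^r\|X\|$. The number of such commutators is at most
$$\prod_{l=0}^{r-1}18(125+l)\le(18\cdot125)^r\,r! .$$
Consequently $\|\operatorname{ad}_H^rX\|\le D^r\,r!\,\|X\|$, with $D=13500$.

Put $\tau_0=1/(6D)$. For $|t|\le3\tau_0$, the $r$-th Taylor term of $\sigma_t(X)$ has norm at most $2^{-r}\|X\|$. This proves the first bound. That term commutes with the $r'$-th Taylor term of $\sigma_{t'}(Y)$ unless $r+r'\ge|x-y|-4$. Summing $2\cdot2^{-r-r'}\|X\|\|Y\|$ over these pairs proves the second bound. $\square$

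## Appendix C. Proof of Lemma 5.1

For real times $t_1>\dots>t_r>t_1-\beta$, the definition of $\mathbb E$ gives
$$\mathbb E\big[X_1[t_1]\cdots X_r[t_r]\big]=\langle\sigma_{t_1}(X_1)\cdots\sigma_{t_r}(X_r)\rangle. \tag{C.1}$$
By invariance under rotations of $\mathbb T$, the difference in the lemma equals
$$-S^2\eta_x\eta_y\int_0^\beta dt\iint\rho(s)\rho(s')\,\Delta(t,s,s')\,ds\,ds',$$
where
$$\Delta(t,s,s')=\mathbb E\big[A_x[t+s]\,B_x[t]\,A_y[s']\,B_y[0]\big]-\big\langle\sigma_t(P_x(s))\,P_y(s')\big\rangle .$$
We distinguish three ranges of $t$, ignoring the null set where two times coincide.

If $2\tau<t<\beta-2\tau$, all four times lie in $(-\tau,\beta-\tau)$, and both times attached to $x$ exceed both times attached to $y$. By (C.1), $\Delta=0$.

If $0<t<2\tau$, all four times lie in $(-\tau,3\tau)$, an interval of length at most $\beta$, so (C.1) applies. The time-ordered product can be brought to the order $\sigma_t(P_x(s))P_y(s')$ by at most four exchanges of a factor attached to $x$ with an adjacent factor attached to $y$. By Lemma 3.1, each exchange changes the product by at most $C2^{-|x-y|/2}$ in norm. Thus $|\Delta|\le C2^{-|x-y|/2}$.

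If $\beta-2\tau<t<\beta$, put $t'=t-\beta$. Cyclicity of the trace gives
$$\langle\sigma_t(P_x(s))P_y(s')\rangle=\langle P_y(s')\,\sigma_{t'}(P_x(s))\rangle .$$
The four times now have representatives in $(-3\tau,\tau)$, and the same exchange argument gives the same bound.

The last two ranges have total length $4\tau\le1$, and $\|\rho\|_1=2$. Integrating the bound on $\Delta$ proves the lemma. $\square$
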